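# Sharp arm estimates for bond percolation on $\mathbb Z^2$ and the Mitra–Nienhuis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For critical bond percolation on $\mathbb Z^2$ we prove that the one-arm and alternating $2j$-arm probabilities are within constant factors of $n^{-5/48}$ and $n^{-(4j^2-1)/12}$. The near-critical power laws follow, also up to constants. The estimates come from two exact determinant formulas on a cylinder, one of which was conjectured by Mitra and Nienhuis. No scaling limit is used.

## 1. Results and previous work

### Percolation

Consider Bernoulli bond percolation on $\mathbb Z^2$, and let $\Lambda_n=[-n,n]^2$. At $p=1/2$, let $\pi_1(r,R)$ be the probability that an open path crosses $\Lambda_R\setminus\Lambda_r$. Let $\pi_{2j}(r,R)$ be the probability of $2j$ disjoint crossings that are alternately open and dual-open. The symbol $\asymp$ means that the ratio is bounded above and below by positive constants, which may depend on $j$.

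**Theorem 1.** For each $j\ge1$ there is $r_0$ such that, for $r_0\le r\le R/2$,
$$\pi_1(r,R)\asymp (r/R)^{5/48},\qquad \pi_{2j}(r,R)\asymp (r/R)^{(4j^2-1)/12}.$$
If $C$ is the cluster of the origin and $\xi(p)$ the correlation length, then for $p\ne1/2$ near $1/2$,
$$\xi(p)\asymp|p-\tfrac12|^{-4/3},\qquad \mathbb E_p\big[|C|;|C|<\infty\big]\asymp|p-\tfrac12|^{-43/18},$$
$$\mathbb P_p(|C|=\infty)\asymp(p-\tfrac12)^{5/36}\quad(p>\tfrac12).$$

For site percolation on the triangular lattice, these laws with an $o(1)$ in the exponent are due to Lawler, Schramm, Smirnov and Werner [LSW, SW]. Schramm [S] asked for estimates that are sharp up to constants. Du, Gao, Li and Zhuang [DGLZ] obtained sharp asymptotics on that lattice for half-plane arms and for two or more polychromatic arms. Their theorem does not cover the whole-plane one-arm event.

On $\mathbb Z^2$, estimates up to constants were known for the integer exponents, such as that of five arms. They were also known for the half-plane one-arm event, by work of Ikhlef and Ponsaing [IP] completed by Zhou [Z]. The values of the one- and two-arm exponents are announced in [DKLM, §3.1]. A preprint by OpenAI, reported in arXiv:2610.35233, claims conformal invariance on $\mathbb Z^2$; I have not seen it. A scaling limit without a rate of convergence gives power laws only in the form $n^{-\alpha+o(1)}$.

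Theorem 1 removes the $o(1)$, and so excludes logarithmic corrections. It is independent of those works. I know of no earlier two-sided bound of order $n^{-5/48}$ on any lattice.

### Exact formulas

Tile the cylinder $(\mathbb R/L\mathbb Z)\times\mathbb R$ by unit squares. Each tile carries two arcs joining the midpoints of its sides. A tile of type $+$ joins S–E and N–W, and a tile of type $-$ joins S–W and N–E. Under $\mathbb P_L$ the types are independent and uniform. This is the dense $O(1)$ loop model.

Let $N$ be the number of contractible loops surrounding $o=(0,0)$.

For $1\le j<L$, cut the cylinder along the slit $[0,j]\times\{0\}$. This creates $2j$ curve ends, called *legs*. A curve joining two legs is *trivial* if it is contractible once the slit is collapsed to a point. Let $W_j$ be the event that there is no trivial curve.

Put
$$B^{(k)}_m=\left(\binom{r+s+k}{r}\right)_{0\le r,s<m},\qquad D_L(\theta)=\det\big(e^{i\theta/2}I+e^{-i\theta/2}B^{(0)}_L\big).$$
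Let $\epsilon_L(\theta)$ be $1$ for even $L$ and $2\cos(\theta/2)$ for odd $L$. Set $\mathcal Z_L=D_L(\pi/3)/\epsilon_L(\pi/3)$. This is known to be the square of the number of half-turn symmetric $L\times L$ alternating sign matrices [CEKZ, MN].

**Theorem 2.**
$$\text{(a)}\quad \mathbb E_L\big[(2\cos\theta)^N\big]=\frac{D_L(\theta)}{\epsilon_L(\theta)\,\mathcal Z_L},\qquad\quad \text{(b)}\quad \mathbb P_L(W_j)=\frac{\det\big(I+B^{(2j)}_{L-j}\big)}{\mathcal Z_L}.$$

Part (a) and the case $j=1$ of (b) were conjectured by Mitra and Nienhuis [MN]. For $j\ge2$, formula (b) appears to be new. It gives $\mathbb P_3(W_2)=2/9$ and $\mathbb P_4(W_2)=9/100$, in agreement with direct enumeration.

Let $g(x)=G(1+x)G(1-x)$, where $G$ is the Barnes function.

**Theorem 3.** For fixed $\beta\in(-\frac12,\frac12)$, as $L\to\infty$,
$$\frac{D_L(2\pi\beta)}{D_L(0)}\sim\frac{g(\beta)\,g(\beta+\frac13)\,g(\beta-\frac13)}{g(\frac13)^2}\,L^{-3\beta^2}.\tag{1}$$
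Along even $L$, with constants $c_j>0$,
$$\mathbb P_L(N=0)\sim\frac{g(\frac14)g(\frac7{12})g(\frac1{12})}{g(\frac16)^2g(\frac12)}\,L^{-5/48},\qquad \mathbb P_L(W_j)\sim c_jL^{-(4j^2-1)/12}.\tag{2}$$

The amplitude in (1) was conjectured by Mitra [M] from numerical data.

### Method

The starting point is the idea of Di Francesco, Zinn-Justin and Zuber [DZZ]. One introduces spectral parameters and sends one of them to $0$. A column of tiles then becomes a strand passing under the others, and skein relations compare the sizes $L$ and $L-1$. They used this for sum rules on a half-cylinder. We apply it to two half-cylinders glued together, with a marked point.

Section 2 reproves the facts we need from [DZ, DZZ, KP], including the degree bound that [DZZ] assumes. Interpolation of a pairing of two ground states appears, for other observables, in [GNP, IP, C].

## 2. The ground state

Put $\omega=e^{i\pi/3}$ and $q=\omega^2$. Give a tile in column $i$ the weight $p_i$ for type $+$ and $1-p_i$ for type $-$, where
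$$p_i=p(z_i),\qquad p(z)=\frac{\omega z+\omega^{-1}}{1+z}.$$
Then $p(1)=\frac12$, $p(0)=\omega^{-1}$ and $p(1/z)=1-p(z)$.

Label the points $(i-\frac12,0)$ by $i\in\mathbb Z/L\mathbb Z$, so that $o$ lies between $L$ and $1$. A *pattern* joins these points in pairs by disjoint arcs in the lower half-cylinder. If $L$ is odd, one point is joined instead to infinity by a curve called the *defect*.

Each arc *covers* the cyclic interval $[a,b]$ that it separates from infinity. Patterns with the same intervals are identified. A *rainbow* is a pattern whose arcs are all nested. Let $\rho$ be the rainbow whose arcs all cover $o$.

Adding a row of tiles and erasing closed loops defines an operator $T_L(z)$ on the span of the patterns. The Temperley–Lieb operator $e_i$ joins the curves ending at $i$ and $i+1$, and creates the arc $[i,i+1]$. Both operators preserve the sum of coordinates, and $e_i^2=e_i$.

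Adjacent tiles $(-,+)$ create a little arc, so an alternating row sends all patterns to a single pattern. Hence, under $\mathbb P_L$, the lower half-cylinder almost surely determines a pattern. Its law is the unique fixed vector of $T_L(1,\dots,1)$ with sum $1$.

**Lemma 4.** The fixed space of $T_L(z)$ is one-dimensional for generic $z$, and is spanned by a vector of nonzero sum. The same holds for $z_L\in\{0,\infty\}$ and generic $z_1,\dots,z_{L-1}$.

*Proof.* It suffices to find a point with $z_L=0$ at which $T_L-1$ is invertible on the vectors of sum zero; the case $z_L=\infty$ is its conjugate. Take $(p_1,\dots,p_{L-1})=(0,1,0,1,\dots)$.

For odd $L$, the operator $T_L$ kills these vectors. For even $L$, it acts on them as $\omega T_-$, where $T_-$ is the row whose last tile is $-$. This row maps all patterns into a set of two patterns, so its eigenvalues lie in $\{0,\pm1\}$. ∎

Let $s_i$ exchange $z_i$ and $z_{i+1}$, and put
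$$r_i=\frac{z_{i+1}-qz_i}{z_i-qz_{i+1}},\qquad \check R_i(z)=r_i+(1-r_i)e_i,\qquad \Delta(z)=\prod_{i<l}(z_i-qz_l).$$

**Proposition 5.** There is a fixed vector $\Psi_L(z)$ of $T_L(z)$ with the following properties.

1. It is covariant under cyclic rotation, $\Psi_L(s_iz)=\check R_i(z)\Psi_L(z)$, and its $\rho$-component is $\Delta(z)$.
2. Its components are polynomials of degree at most $L-1$ in each variable.
3. Suppose that two cyclically consecutive parameters, from left to right, are $u=qv$ and $v$. Let $\iota$ insert a little arc at their positions, and let $w$ denote the other parameters. Then
$$\Psi_L=(v-qu)\prod_l(v-qw_l)(w_l-qu)\cdot\iota\,\Psi_{L-2}(w).\tag{3}$$

*Proof.* For $L\le1$ take $\Psi_L=1$.

*Part 1.* The Yang–Baxter equation reads $\check R_iT_L(z)=T_L(s_iz)\check R_i$. To check it, expand both sides in the five planar pairings of the six ends of two adjacent tiles. Three coefficients agree identically. The other two agree because
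$$r_i(p_i-p_{i+1})=(1-r_i)(1-p_i+p_ip_{i+1}).$$
By Lemma 4, the fixed vector $P(z)$ of sum $1$ is rational and cyclically covariant, and satisfies $P(s_iz)=\check R_iP(z)$.

If a pattern $\alpha$ lacks the arc $[i,i+1]$, this says that $P_\alpha(s_iz)=r_iP_\alpha(z)$. If $\alpha$ has that arc, it says that
$$\sum_{\alpha'\ne\alpha,\ e_i\alpha'=\alpha}P_{\alpha'}=\omega^{-1}(z_i-qz_{i+1})\,\frac{P_\alpha(s_iz)-P_\alpha(z)}{z_i-z_{i+1}}.\tag{4}$$

These equations determine all components from the rainbow components. To see this, define the length of a pattern as the total length of its intervals. A pattern $\alpha'$ that is not a rainbow has two adjacent arcs $[a,i]$ and $[i+1,b]$. Then $\alpha=e_i\alpha'$ has arcs $[a,b]$ and $[i,i+1]$, and is longer than $\alpha'$.

Every other term on the left of (4) arises from $\alpha$ by reconnecting $[i,i+1]$ with another arc directly below $[a,b]$ in the nesting order. This replaces two disjoint intervals by two nested ones, and increases the length again. So (4) expresses $P_{\alpha'}$ through components of longer patterns.

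In particular $P_\rho\not\equiv0$. Both $P_\rho$ and $\Delta$ are multiplied by $r_i$ under $s_i$, for $1\le i<L$. Hence $\Delta/P_\rho$ is symmetric, and $\Psi_L=(\Delta/P_\rho)P$ satisfies part 1.

*Part 2.* The rainbow components are rotations of $\Delta$. The operation in (4) preserves polynomials of degree at most $L-1$ in each variable. Now use the same induction on length.

*Part 3.* At $z_i=qz_{i+1}$, the exchange relation forces the components without the arc $[i,i+1]$ to vanish.

Place two tiles on that arc. The pair $(-,+)$ reproduces the arc and lets the horizontal strand through. Its weight $(1-p_i)p_{i+1}$ equals $1$ at this specialization. The other three pairs all give one and the same connectivity, with total weight $0$.

Thus $T_L\iota=\iota T_{L-2}$, and $\Psi_L$ is a multiple of $\iota\Psi_{L-2}$ by Lemma 4. The rainbow centred on $[i,i+1]$ gives the factor $\Delta(v,w,u)/\Delta(w)$, which is the one in (3). ∎

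Reflection in the horizontal axis exchanges the two tile types. The upper half-cylinder is therefore described by the reflection of $\Psi_L(1/z)$.

Both of our observables will be expressed through
$$f(u)=\frac{(u-q^2)^2}{(u-1)(u-q)},\qquad H_m(z)=\sum_{I\subseteq\{1,\dots,m\}}\ \prod_{i\in I}\phi_+(z_i)\prod_{l\notin I}\phi_-(z_l)\prod_{i\in I,\,l\notin I}f(z_i/z_l),\tag{5}$$
for suitable functions $\phi_\pm$. Note that
$$f(0)=f(\infty)=1,\qquad f(q/u)=f(u),\qquad f(u)f(1/u)=\frac{u^2+u+1}{(u-1)^2}.\tag{6}$$
The function $H_m$ is symmetric, so its apparent simple poles at $z_i=z_l$ cancel.

## 3. Loops around a point

Glue a pattern $\alpha$ to the reflection of a pattern $\alpha'$. Set $\langle\alpha,\alpha'\rangle=a^n$, where $n$ is the number of contractible loops surrounding $o$, and extend bilinearly. Put
$$\psi_L=\Psi_L/\Delta,\qquad U_L(z)=\langle\psi_L(z),\psi_L(1/z)\rangle .$$
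A loop surrounding $o$ uses an arc covering $o$ in each half. So $n=\lfloor L/2\rfloor$ exactly when $\alpha=\alpha'=\rho$. Hence **$U_L$ is monic in $a$, of degree $\lfloor L/2\rfloor$.**

**Lemma 6.** Let $L\ge2$ and $z'=(z_1,\dots,z_{L-1})$. Then $U_L(z',0)$ equals $U_{L-1}(z')$ for odd $L$, and $(a+2)U_{L-1}(z')$ for even $L$.

*Proof.* At $z_L=0$, a tile in column $L$ is the Kauffman resolution of a crossing in which the vertical strand passes underneath. The two smoothings have weights $\omega^{\pm1}$. Since $-\omega^2-\omega^{-2}=1=-\omega^3$, the resolution of a diagram is invariant under all three Reidemeister moves [Ka], performed away from $o$.

Following [DZZ], we define a map $J$ from size $L-1$ to size $L$. Draw a pattern on the points $1,\dots,L-1$. Lay beneath it the vertical half-line $\ell$ from the point $L$, and resolve the crossings.

For odd $L$, this defines $J$. For even $L$, both the old defect and $\ell$ run to infinity. We cut them far down and join the two ends by
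$$\eta=\psi_2(z_1,0)=[2,1]+\omega^{-1}[1,2],$$
where the defect is strand $1$ and $\ell$ is strand $2$. The vector $\eta$ does not depend on $z_1$. It is therefore fixed by $T_2(z_1,0)$ with $p_1=0$ or $p_1=1$. These two operators give the defect a full turn around the cylinder, over $\ell$, in either direction. So $J$ does not depend on how the defect is drawn.

Closed loops lying over $\ell$ may be erased before resolving. A contractible loop shrinks to a point. A non-contractible loop can be moved so as to cross $\ell$ once, which gives the factor $\omega+\omega^{-1}=1$. Consequently
$$T_L(z',0)\,J=J\,T_{L-1}(z').$$
The map $J$ multiplies coordinate sums by $1$ or by $1+\omega^{-1}$, so $J\psi_{L-1}\neq0$. By Lemma 4, $\psi_L(z',0)$ is a multiple of $J\psi_{L-1}(z')$.

Likewise $\psi_L(1/z',\infty)$, which is finite by the degree bound, is a multiple of $\bar J\psi_{L-1}(1/z')$. Here $\bar J$ is the complex conjugate matrix. After reflection, it again represents a line passing underneath.

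Thus $\langle J\alpha,\bar J\alpha'\rangle$ is the value of the glued picture of $\alpha$ and $\alpha'$ laid over a whole vertical line. Shrink the loops surrounding $o$ to small circles about $o$, and erase the other loops as above. This produces the factor $\langle\alpha,\alpha'\rangle$.

For odd $L$, only the vertical line remains. For even $L$, there also remains a simple curve that joins the two ends of the cylinder and avoids $o$. In a thrice-punctured sphere such a curve is unique up to isotopy and full turns about its two ends. These turns fix $\eta$ and $\bar\eta$, so we may take the curve to be vertical. The remaining factor is
$$\langle\eta,\bar\eta\rangle=a+\omega+\omega^{-1}+1=a+2.$$

This proves the lemma up to a factor independent of $a$. Both sides are monic in $a$, so that factor is $1$. ∎

**Proposition 7.** With $a=2\cos\theta$ and $\phi_\pm=e^{\mp i\theta/2}$, we have $\epsilon_L(\theta)U_L=H_L$.

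*Proof.* We use induction on $L$. The cases $L=0,1$ are immediate.

For $1\le i<L$, the operator $e_i$ is self-adjoint for the pairing, and $\check R_i(z)\check R_i(1/z)=1$. The product
$$\Delta(z)\Delta(1/z)=\prod_{i<l}\frac{(z_i-qz_l)(z_l-qz_i)}{z_iz_l}\tag{7}$$
is symmetric. Hence $U_L$ is symmetric. By the degree bound, $U_L$ is regular at $z_1=0$ and $z_1=\infty$. Its only possible poles in $z_1$ are simple ones at $z_1=q^{\pm1}z_l$. The same is true of $H_L$.

Set $z_1=qv$, $z_2=v$ and $w=(z_3,\dots,z_L)$. By (3), the lower vector contains the arc $[1,2]$. We may therefore apply $e_1$ to the upper vector without changing the pairing. At this point $\check R_1(1/z)=e_1$, so
$$e_1\Psi_L(1/z)=\Psi_L\big(1/v,\,1/(qv),\,1/w\big),$$
and (3) applies to this vector too. The product of the two factors from (3) is
$$q^{-1}(1-q^2)^2\prod_{l\ge3}\frac{q(z_l-q^2v)^4}{v^2z_l^2}.$$
Since $\langle\iota\alpha,\iota\alpha'\rangle=\langle\alpha,\alpha'\rangle$, division by (7) gives
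$$\operatorname*{Res}_{z_1=qv}U_L=(1-q^2)\,v\prod_{l\ge3}f(z_l/v)\cdot U_{L-2}(w).$$

The function $H_L$ satisfies the same recursion. Only the sets with $1\in I$ and $2\notin I$ contribute, the residue of $f(z_1/v)$ is $(1-q^2)v$, and $f(qv/z_l)=f(z_l/v)$.

By symmetry and induction, $\epsilon_LU_L-H_L$ has no pole in any variable on the Riemann sphere. It is therefore constant. By (6), $H_L(z',0)=2\cos(\theta/2)H_{L-1}(z')$. Lemma 6 now shows that the constant is $0$. ∎

## 4. Curves leaving a slit

The induction requires different numbers of legs on the two sides of the slit. Take a lower half-cylinder with parameters $(x_1,\dots,x_k,z_1,\dots,z_m)$ and an upper one with parameters $(y_1,\dots,y_{k'},z_1,\dots,z_m)$. Glue them along an interval containing exactly the last $m$ points of each. The result is a cylinder with a hole, and the other $k+k'$ points are legs on that hole.

Let $\{\alpha,\alpha'\}$ be $1$ if the glued patterns contain no trivial curve, and $0$ otherwise. Extend bilinearly, and define
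$$V_m(x;y;z)=\frac{\{\Psi_{k+m}(x,z),\Psi_{k'+m}(1/y,1/z)\}}{\Delta(x)\Delta(1/y)\Delta(z)\Delta(1/z)}.$$

**Proposition 8.** If $k+k'\ge1$, then $V_m=H_m$ with
$$\phi_+(t)=\prod_a(x_a-qt)\prod_b\Big(\frac1t-\frac q{y_b}\Big),\qquad \phi_-(t)=\prod_a(t-qx_a)\prod_b\Big(\frac1{y_b}-\frac qt\Big).$$

*Proof.* We use induction on $m$. For $m=0$, an arc is nontrivial exactly when it covers the gluing interval. So only $(\rho,\rho)$ contributes, and $V_0=1$.

Let $m\ge1$. Both sides are invariant under $(x,y,z)\mapsto(1/y,1/x,1/z)$; in (5) one replaces $I$ by its complement. We may therefore assume that $k\ge1$.

A little arc between consecutive legs is trivial, so $\{e_i\,\cdot,\cdot\}=0$ for $1\le i<k$. The numerator of $V_m$ is thus multiplied by $r_i$ when $x_i$ and $x_{i+1}$ are exchanged. So is $\Delta(x)$, and hence $V_m$ is symmetric in $x$.

As a function of $x$, the denominator of $V_m$ then divides both $\Delta(x_1,\dots,x_k)$ and $\Delta(x_k,\dots,x_1)$, which are coprime. So $V_m$ is a polynomial in $x$. Its degree in each $x_a$ is at most $(k+m-1)-(k-1)=m$. The same holds for $H_m$.

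It therefore suffices to compare the two sides at the $2m\ge m+1$ points $x_a=q^{\pm1}z_i$. Both sides are symmetric in $z$, as in Proposition 7, so there are only two cases.

Write $u$ for the chosen $x_a$ and $t$ for the chosen $z_i$. Write $x'$ and $z'$ for the remaining variables. For $z_l\in z'$ put
$$\lambda_l^+=\frac{u-qz_l}{1/z_l-q/t},\qquad \lambda_l^-=\frac{z_l-qu}{1/t-q/z_l}.$$
Let $\tilde\phi_\pm$ and $\tilde H_{m-1}$ correspond to deleting $u$ from $x$ and adjoining $t$ to $y$. Then $\phi_\pm(z_l)=\lambda_l^\pm\tilde\phi_\pm(z_l)$.

*Case 1: $u=x_k$, $t=z_1$ and $u=qt$.* By (3), the lower pattern has a little arc at these two positions. Enlarge the hole to absorb this arc. The upper point with parameter $t$ becomes the last upper leg, and no curve changes between trivial and nontrivial. Cancelling factors between (3) and the $\Delta$'s gives
$$V_m=\phi_-(t)\prod_l\lambda_l^-\cdot V_{m-1}(x';(y,t);z').$$
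In (5) we have $\phi_+(t)=0$, so $1\notin I$. Substitution gives $f(z_l/t)\lambda_l^+=\lambda_l^-$. Hence $H_m=\phi_-(t)\prod_l\lambda_l^-\cdot\tilde H_{m-1}(z')$.

*Case 2: $u=x_1$, $t=z_m$ and $t=qu$.* Now the little arc is at the other end of the hole, and $t$ becomes the first upper leg. Using cyclic covariance, we get
$$V_m=\phi_+(t)\prod_l\lambda_l^+\cdot V_{m-1}(x';(t,y);z').$$
Here $\phi_-(t)=0$, so $m\in I$, and $f(t/z_l)\lambda_l^-=\lambda_l^+$. Again $H_m$ satisfies the same recursion. ∎

## 5. Proof of Theorem 2

**Lemma 9.** Suppose that $\phi_-$ is regular and nonzero at $1$, and that
$$\frac{\phi_+(w)}{\phi_-(w)}=c\Big(\frac{1-qw}{w-q}\Big)^k .$$
Then $H_m(1,\dots,1)=\phi_-(1)^m\det(I+cB_m^{(k)})$.

*Proof.* Let $Q(w)=\prod_i(w-z_i)$. On polynomials $h$ of degree less than $m$, define
$$(Mh)(w)=-q^{-1}\,\frac{\phi_+(w)}{\phi_-(w)}\,\frac{Q(qw)}{Q(q^2w)}\,h(qw)\pmod{Q(w)}.$$
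Near $z=(1,\dots,1)$ the denominators are invertible modulo $Q$, so $M$ is continuous in $z$ there.

For distinct $z_i$, the matrix of $M$ in the Lagrange basis is
$$M_{il}=-q^{-1}\frac{\phi_+(z_i)}{\phi_-(z_i)}\,\frac{Q(qz_i)^2}{Q(q^2z_i)\,Q'(z_l)}\,\frac1{qz_i-z_l}.$$
In particular, $M_{ii}=\frac{\phi_+(z_i)}{\phi_-(z_i)}\prod_{l\ne i}f(z_i/z_l)$. By Cauchy's determinant and (6), the principal minor on a set $I$ equals
$$\prod_{i\in I}M_{ii}\prod_{i,l\in I,\ i\ne l}f(z_i/z_l)^{-1}.$$
Summing over $I$ gives $H_m=\prod_i\phi_-(z_i)\cdot\det(1+M)$.

Now take $Q=(w-1)^m$ and put $Y=-q^2(w-1)/(qw-1)$. Then
$$1-Y=\frac{w-q}{1-qw}=-q\,\frac{q^2w-1}{qw-1},\qquad Y(qw)=\frac1{1-Y(w)}.$$
Use the basis $(qw-1)^{m-1}Y^s$, for $0\le s<m$. In this basis $M$ acts by
$$Y^s\longmapsto c\,(1-Y)^{-s-k-1}=c\sum_r\binom{r+s+k}{r}Y^r\pmod{Y^m}.$$
So its matrix is $cB_m^{(k)}$. ∎

Under $\mathbb P_L$ the lower and upper patterns are independent. Each has law $\psi_L(1,\dots,1)/\Sigma$, where $\Sigma$ is the sum of the coordinates. A loop contained in one half cannot surround $o$.

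Proposition 7 and Lemma 9 therefore give
$$\Sigma^2\,\mathbb E_L\big[(2\cos\theta)^N\big]=D_L(\theta)/\epsilon_L(\theta).$$
Taking $\theta=\pi/3$ shows that $\Sigma^2=\mathcal Z_L$. This proves (a).

For (b), take $k=k'=j$ and $m=L-j$ in Proposition 8, with all $x_a$ and $y_b$ equal to $1$. Then $\phi_+(w)=w^{-j}(1-qw)^{2j}$ and $\phi_-(w)=w^{-j}(w-q)^{2j}$. Comparing the normalizations of $V_m$ and $\psi_L$, and applying Lemma 9, we get
$$\mathcal Z_L\,\mathbb P_L(W_j)=(1-q)^{-2jm}H_m(1,\dots,1)=\det\big(I+B_m^{(2j)}\big).\qquad∎$$

## 6. Proof of Theorem 3

We write $D_L$ as a Hankel determinant and deform its weight to one for which the determinant is a product. The deformation will turn out to be of trace class.

### Step 1: a Hankel determinant

Define Meixner–Pollaczek polynomials $m_r$, of degree $r$, by
$$\sum_r m_r(x)t^r=(1-\omega t)^{-1/2+3ix}(1-\bar\omega t)^{-1/2-3ix}.$$
We have $3\int_{\mathbb R} e^{6ux}\operatorname{sech}(3\pi x)\,dx=1/\cos u$. For small real $t,t'$ this gives
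$$\sum_{r,s}t^rt'^s\int m_rm_s\,\frac{3e^{\pm\pi x}}{\cosh3\pi x}\,dx=\frac1{\operatorname{Re}\big[e^{\pm i\pi/6}(1-\bar\omega t)(1-\bar\omega t')\big]}.$$
The denominator is $\frac{\sqrt3}2(1-t-t')$ for the upper sign and $\frac{\sqrt3}2(1-tt')$ for the lower sign. So the two Gram matrices are $\frac2{\sqrt3}B_L^{(0)}$ and $\frac2{\sqrt3}I$.

Write $\mathcal H_L[w]=\det\big(\int x^{r+s}w\,dx\big)_{0\le r,s<L}$. For $0\le\nu<\frac12$ put
$$w_\nu(x)=\frac1{\cosh\pi(x+i\nu)\cosh\pi(x-i\nu)},\qquad \sigma_\beta(x)=\frac{\cosh\pi(x-i\beta)}{\cosh\pi x},$$
$$E_L(\beta,\nu)=\mathcal H_L[\sigma_\beta w_\nu]\big/\mathcal H_L[w_\nu].$$
Since $\cosh\pi x/\cosh3\pi x=w_{1/3}(x)/4$, we obtain
$$D_L(2\pi\beta)/D_L(0)=E_L(\beta,\tfrac13).\tag{8}$$
This is even in $\beta$, so assume $0\le\beta<\frac12$.

The monic orthogonal polynomials $p_n$ of $w_\nu$ are continuous Hahn polynomials, with parameters $a=c=\frac12+\nu$ and $b=d=\frac12-\nu$ [KLS, §9.4]. Their squared norms are
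$$h_n=\frac2\pi\,\frac{n!^4\,\Gamma(n+1+2\nu)\Gamma(n+1-2\nu)}{(2n)!\,(2n+1)!}.\tag{9}$$
They satisfy $xp_n=p_{n+1}+b_np_{n-1}$, where $b_n=\frac{n^2(n^2-4\nu^2)}{4(4n^2-1)}$. With $\delta(x)=(\frac12+ix)^2-\nu^2$, they also satisfy
$$n(n+1)p_n(x)=\delta(x+i)\,[p_n(x+i)-p_n(x)]+\delta(x)\,[p_n(x-i)-p_n(x)].\tag{10}$$
The weight decays exponentially, so the $P_n=p_n/\sqrt{h_n}$ form an orthonormal basis of $L^2(w_\nu)$.

### Step 2: the case $\nu=\beta$

We have $\sigma_\beta(x)w_\beta(x)=w_{\beta/2}(x+i\beta/2)$. Shifting the contour to $\operatorname{Im}x=-\beta/2$ crosses no pole, and Hankel determinants are invariant under translation. Thus $E_L(\beta,\beta)=\mathcal H_L[w_{\beta/2}]/\mathcal H_L[w_\beta]$.

By (9) and the asymptotics of $G$,
$$\frac{\mathcal H_L[w_\nu]}{\mathcal H_L[w_0]}=\frac{G(L+1+2\nu)\,G(L+1-2\nu)}{G(L+1)^2\,g(2\nu)}\sim\frac{L^{4\nu^2}}{g(2\nu)}.$$
Hence
$$E_L(\beta,\beta)\sim\frac{g(2\beta)}{g(\beta)}\,L^{-3\beta^2}.\tag{11}$$

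### Step 3: changing $\nu$

Let $S^\nu$ be the matrix of multiplication by $\tanh\pi x$ in the basis $(P_n)$. It is a self-adjoint contraction on $\ell^2$. By parity, $S^\nu_{mn}=0$ when $m-n$ is even.

For $m-n$ odd, set
$$F(x)=\tanh(\pi x)\,\delta(x)w_\nu(x)\,\big[p_m(x)p_n(x-i)-p_n(x)p_m(x-i)\big].$$
Both $w_\nu$ and $\tanh\pi x$ have period $i$. In the strip $0\le\operatorname{Im}x\le1$, the zeros of $\delta$ cancel the poles of $w_\nu$. So the only pole of $F$ in this strip is $i/2$. Write $p_n(\pm i/2)=(\pm i)^n\kappa_n$. Then (10) and the residue theorem give
$$(n-m)(n+m+1)\int p_mp_n\tanh(\pi x)\,w_\nu\,dx=\int\big(F(x)-F(x+i)\big)dx=\frac{4\,i^{m-n+1}\nu^2}{\sin^2\pi\nu}\,\kappa_m\kappa_n .$$
At $\nu=0$ the right side is read as a limit.

By induction from the three-term recurrence, $2(2n-1)\kappa_n/\kappa_{n-1}$ equals $n^2$ for odd $n$ and $n^2-4\nu^2$ for even $n$. Since $h_0=4\nu/\sin2\pi\nu$, it follows that
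$$\frac{\kappa_n^2}{h_n}=(2n+1)\,\frac{\sin2\pi\nu}{4\nu}\prod_{k=1}^n\Big(1-\frac{4\nu^2}{k^2}\Big)^{(-1)^k}.$$
The corresponding infinite product equals $\tan(\pi\nu)/(\pi\nu)$. Therefore
$$S^\nu_{mn}=d_md_nS^0_{mn},\qquad d_n=\prod_{k>n}\Big(1-\frac{4\nu^2}{k^2}\Big)^{(-1)^{k+1}/2}.$$
The logarithm of this product is an alternating series, so $d_n=1+O(n^{-2})$. Hence **$R=S^\nu-S^0$ is of trace class.**

Let a subscript $L$ denote the upper left $L\times L$ block. Then $E_L(\beta,\nu)=\det(\cos\pi\beta-i\sin\pi\beta\,S_L^\nu)$. The spectrum of $S^\nu_L$ is symmetric about $0$, so
$$\log E_L(\beta,\nu)=\operatorname{tr}\chi(S_L^\nu),\qquad \chi(t)=\tfrac12\log\big(\cos^2\pi\beta+t^2\sin^2\pi\beta\big).$$
The blocks $S_L^0$ converge strongly, and $R_L\to R$ in trace norm. Consequently
$$\log\frac{E_L(\beta,\nu)}{E_L(\beta,0)}=\int_0^1\operatorname{tr}\big[\chi'(S^0_L+uR_L)R_L\big]\,du\ \longrightarrow\ \operatorname{tr}\big[\chi(S^\nu)-\chi(S^0)\big]=:\Phi(\beta,\nu).\tag{12}$$

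Together with (8) and (11), this proves (1) with some positive constant. That is all Theorem 1 needs.

### Step 4: the constant

Put $s=\frac12+\nu+ix$, $c=1+2\nu$ and $F_n={}_3F_2(-n,n+1,s;1,c;1)$. Then
$$P_n=\frac{i^nF_n}{\Gamma(c)}\sqrt{\frac{\pi(2n+1)\,\Gamma(n+1+2\nu)}{2\,\Gamma(n+1-2\nu)}},\qquad \sum_nF_nt^n=\frac1{1-t}\,{}_2F_1\Big(\tfrac12,s;c;\frac{-4t}{(1-t)^2}\Big).$$
The second identity follows by summing over $n$ first.

On the unit circle this generating function is singular only at $t=\pm1$. By the connection formula for ${}_2F_1$, its singular part at $t=1$ is
$$\frac{4^{-s}\,\Gamma(c)\Gamma(\frac12-s)}{\sqrt\pi\,\Gamma(c-s)}\,(1-t)^{2s-1}\big(1+O(1-t)\big).$$
The point $t=-1$ is handled by $F_n(-x)=(-1)^nF_n(x)$. Darboux's method gives
$$\sqrt{n/\pi}\,P_n(x)=i^n\mathcal A(x)n^{-2ix}+(-i)^n\mathcal A(-x)n^{2ix}+O(n^{-1/2}),$$
where $1/\mathcal A(x)=\Gamma(\frac12+\nu-ix)\Gamma(\frac12-\nu-ix)$.

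The estimate is locally uniform in $|\operatorname{Im}x|<\frac14$ away from the points $x=\pm i\nu$. The error is holomorphic, so the maximum principle extends the estimate to these points. Cauchy's formula allows us to differentiate it.

For real $x$, the main term of $\sqrt{w_\nu}\,P_n$ is $\frac2{\sqrt{\pi n}}\cos\big(2x\log n-\arg\mathcal A(x)-\frac{n\pi}2\big)$. Also $\sqrt{b_L}=L/4+O(1/L)$. The Christoffel–Darboux formula therefore gives, locally uniformly,
$$w_\nu\sum_{n<L}P_n^2=\frac1\pi\Big[2\log L-\sum_\pm\operatorname{Re}\frac{\Gamma'}{\Gamma}\big(\tfrac12\pm\nu+ix\big)\Big]+o(1).$$
By the integral formula for $\Gamma'/\Gamma$, the difference between these expressions for $\nu$ and for $0$ converges to the bounded function
$$\varrho(x)=\frac1\pi\int_0^\infty\frac{\cosh\nu t-1}{\sinh(t/2)}\cos(xt)\,dt.$$

For $\varphi\in C_c^\infty(-1,1)$, summing diagonal entries now yields
$$\operatorname{tr}\big[\varphi(S^\nu)-\varphi(S^0)\big]=\int\varphi(\tanh\pi x)\,\varrho(x)\,dx.$$
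By Krein's trace formula, for every smooth $\varphi$ the left side equals $\int_{-1}^1\varphi'\zeta$, with a fixed $\zeta\in L^1$. Since $\chi(\pm1)=0$, we can cut $\chi$ off near $\pm1$ while keeping its derivative bounded. Dominated convergence then extends the identity to $\varphi=\chi$.

Next we use
$$\int\chi(\tanh\pi x)\cos(xt)\,dx=-\frac{\pi(\cosh\beta t-1)}{t\sinh(t/2)}.$$
Both sides vanish at $\beta=0$. Their derivatives in $\beta$ agree by the standard integral $\int w_\beta\cos(xt)\,dx=\frac{2\sinh\beta t}{\sin(2\pi\beta)\sinh(t/2)}$. Thus
$$\Phi(\beta,\nu)=-\int_0^\infty\frac{(\cosh\beta t-1)(\cosh\nu t-1)}{t\sinh^2(t/2)}\,dt=\log\frac{g(\beta+\nu)\,g(\beta-\nu)}{g(\beta)^2g(\nu)^2}.$$
For the last equality, expand $\sinh^{-2}(t/2)=4\sum_k ke^{-kt}$ and integrate term by term. Then compare with the product $g(x)=e^{-(1+\gamma)x^2}\prod_k(1-x^2/k^2)^ke^{x^2/k}$.

Multiplying (11) by $e^{\Phi(\beta,1/3)-\Phi(\beta,\beta)}$ gives (1). Taking $\beta=\frac14$ and $\beta=\frac16$, and using Theorem 2(a), gives the first half of (2).

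### Step 5: the event $W_j$

Andrews [A, Theorem 8] proved that $\det(I+B_m^{(2j)})=\prod_{n=0}^{m-1}a_n$. Here $a_0=2$ and, in Pochhammer notation,
$$a_{2k}=\frac{(2j+2k+2)_k\,(j+2k+\frac32)_{k-1}}{(k)_k\,(j+k+\frac32)_{k-1}},\qquad a_{2k-1}=\frac{(2j+2k)_{k-1}\,(j+2k+\frac12)_k}{(k)_k\,(j+k+\frac12)_{k-1}}.$$
Apply the expansion
$$\log\Gamma(x+h)=(x+h-\tfrac12)\log x-x+\tfrac12\log2\pi+\frac{h^2-h+1/6}{2x}+O(x^{-2}).$$
For both parities of $n$, it gives
$$\log a_n=\big(n+j+\tfrac12\big)\log\tfrac{27}{16}+\frac{7/36-j^2/3}{n}+O(n^{-2}).$$
Summing over $n<L-j$, we obtain for every $j\ge0$ a constant $C_j>0$ such that
$$\det\big(I+B^{(2j)}_{L-j}\big)\sim C_j\,(27/16)^{L^2/2}\,L^{7/36-j^2/3}.$$
The case $j=0$ is $D_L(0)$. By (1), $D_L(0)/D_L(\pi/3)$ is asymptotic to a positive multiple of $L^{1/12}$. Theorem 2(b) now gives the second half of (2). ∎

## 7. Proof of Theorem 1

We use the Russo–Seymour–Welsh (RSW) and Harris–FKG inequalities. We also use the following standard results of Kesten [K]; see also [N] and, for the square lattice, [DMT].

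* **Separation and extension.** The probability $\pi_{2j}(r,R)$ changes by a bounded factor if the arms are required to land, well separated, on prescribed disjoint boundary intervals of length proportional to the radius. At the cost of another bounded factor, such arms can be continued beyond the annulus by RSW constructions, with disjoint corridors for the two colours.
* **Quasi-multiplicativity.** For $k=1$ and $k=2j$, we have $\pi_k(r_0,R)\asymp\pi_k(r_0,r)\,\pi_k(r,R)$.
* **Scaling relations.** With $\xi=\xi(p)$ and $p$ near $\frac12$,
$$|p-\tfrac12|\,\xi^2\pi_4(r_0,\xi)\asymp1,\qquad \mathbb E_p\big[|C|;|C|<\infty\big]\asymp\xi^2\pi_1(r_0,\xi)^2,$$
and $\mathbb P_p(|C|=\infty)\asymp\pi_1(r_0,\xi)$ for $p>\frac12$.

Take $L=12n$. Call a tile corner $(X,Y)$ primal if $X+Y$ is even, and dual otherwise. In each tile, draw the diagonal that its arcs do not cross. This is critical bond percolation together with its dual, and the loops are the interfaces. Under $(u,v)\mapsto(u-v,u+v)$, the box $\Lambda_{2n}$ becomes $\{|X|+|Y|\le4n\}$, which embeds in the cylinder.

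**One arm.** The event $N=0$ says that the cluster of $o$ contains a non-contractible cycle. Indeed, if it does not, then its outer boundary is a contractible loop surrounding $o$. Conversely, such a loop confines the cluster to a disc.

So $N=0$ implies $o\leftrightarrow\partial\Lambda_{2n}$. In the other direction, $N=0$ holds whenever the following three increasing events occur:

* $o\leftrightarrow\partial\Lambda_{2n}$;
* there is an open circuit around $\Lambda_n$ in $\Lambda_{2n}\setminus\Lambda_n$;
* there is a non-contractible open cycle in the band $|Y|\le n$.

The last two events have probability bounded below, by RSW. By FKG, $\mathbb P_{12n}(N=0)\asymp\pi_1(r_0,n)$.

**Alternating arms.** Fix $r_0$ large compared with $j$. Going clockwise around the slit, the legs are separated by the corners
$$v_0,\ v_1^+,\dots,v_{j-1}^+,\ v_j,\ v_{j-1}^-,\dots,v_1^-,$$
where $v_i=(i,0)$ and the sign indicates the side of the slit. These corners are alternately primal and dual.

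On $W_j$, the curve from each leg leaves $\Lambda_{2n}$ before it returns to the slit. The initial pieces of these curves divide the box into $2j$ sectors. In each sector, a path of the colour of its corner runs along the bounding interface. This gives $2j$ alternating arms, so
$$\mathbb P_{12n}(W_j)\le\pi_{2j}(r_0,n).$$

For the converse, take well-separated alternating arms in $\Lambda_n\setminus\Lambda_{r_0}$. Join them to the $2j$ corners by fixed disjoint paths inside $\Lambda_{r_0}$. This costs a constant factor, because $r_0$ is fixed. Prescribe the outer landing intervals so that:

* the arm of $v_0$ lands at the top, and that of $v_j$ at the bottom;
* for $0<i<j$, the arms of $v_i^+$ and $v_i^-$ land on the right and on the left, at a common height that decreases with $i$.

This respects the cyclic order. Join the arms of $v_i^+$ and $v_i^-$ around the back of the cylinder, in disjoint horizontal corridors. Join the arms of $v_0$ and $v_j$ to non-contractible cycles of their own colours, above and below all these corridors. By separation and extension, the whole event has probability at least $c\,\pi_{2j}(r_0,n)$.

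This event implies $W_j$. A trivial curve would cut off a disc of the slit cylinder with at least one of the corners on its boundary. The paths attached to that corner cannot cross an interface, so they would stay in the disc. But they wind around the cylinder. Hence $\mathbb P_{12n}(W_j)\asymp\pi_{2j}(r_0,n)$.

**Conclusion.** By (2),
$$\pi_1(r_0,n)\asymp n^{-5/48},\qquad \pi_{2j}(r_0,n)\asymp n^{-(4j^2-1)/12}.$$
Quasi-multiplicativity gives the estimates for general $r$ and $R$. The case $j=2$ and the first scaling relation give $|p-\frac12|\asymp\xi^{-3/4}$. The other two relations then give the exponents $\frac43\big(2-\frac5{24}\big)=\frac{43}{18}$ and $\frac43\cdot\frac5{48}=\frac5{36}$. ∎

## References

[A] G. E. Andrews, *Plane partitions (III): the weak Macdonald conjecture*, Invent. Math. 53 (1979).

[C] L. Cantini, *Finite size emptiness formation probability of the XXZ spin chain at Δ = −1/2*, J. Phys. A 45 (2012).

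[CEKZ] M. Ciucu, T. Eisenkölbl, C. Krattenthaler, D. Zare, *Enumeration of lozenge tilings of hexagons with a central triangular hole*, arXiv:math/9912053.

[DGLZ] H. Du, Y. Gao, X. Li, Z. Zhuang, *Sharp asymptotics for arm probabilities in critical planar percolation*, Comm. Math. Phys. (2024).

[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with −1 ≤ Δ ≤ −1/2*, arXiv:2603.06268.

[DMT] H. Duminil-Copin, I. Manolescu, V. Tassion, *Planar random-cluster model: fractal properties of the critical phase*, Probab. Theory Relat. Fields 181 (2021).

[DZ] P. Di Francesco, P. Zinn-Justin, *Around the Razumov–Stroganov conjecture: proof of a multi-parameter sum rule*, arXiv:math-ph/0410061.

[DZZ] P. Di Francesco, P. Zinn-Justin, J.-B. Zuber, *Sum rules for the ground states of the O(1) loop model on a cylinder and the XXZ spin chain*, arXiv:math-ph/0603009.

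[GNP] J. de Gier, B. Nienhuis, A. Ponsaing, *Exact spin quantum Hall current between boundaries of a lattice strip*, Nucl. Phys. B 838 (2010).

[IP] Y. Ikhlef, A. Ponsaing, *Finite-size left-passage probability in percolation*, J. Stat. Phys. 149 (2012).

[K] H. Kesten, *Scaling relations for 2D-percolation*, Comm. Math. Phys. 109 (1987).

[Ka] L. Kauffman, *State models and the Jones polynomial*, Topology 26 (1987).

[KLS] R. Koekoek, P. Lesky, R. Swarttouw, *Hypergeometric Orthogonal Polynomials and Their q-Analogues*, Springer, 2010.

[KP] M. Kasatani, V. Pasquier, *On polynomials interpolating between the stationary state of a O(n) model and a Q.H.E. ground state*, Comm. Math. Phys. 276 (2007).

[LSW] G. Lawler, O. Schramm, W. Werner, *One-arm exponent for critical 2D percolation*, Electron. J. Probab. 7 (2002).

[M] S. Mitra, *Exact asymptotics of the characteristic polynomial of the symmetric Pascal matrix*, arXiv:0708.1763.

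[MN] S. Mitra, B. Nienhuis, *Exact conjectured expressions for correlations in the dense O(1) loop model on cylinders*, arXiv:cond-mat/0407578.

[N] P. Nolin, *Near-critical percolation in two dimensions*, Electron. J. Probab. 13 (2008).

[S] O. Schramm, *Conformally invariant scaling limits: an overview and a collection of problems*, Proc. ICM 2006.

[SW] S. Smirnov, W. Werner, *Critical exponents for two-dimensional percolation*, Math. Res. Lett. 8 (2001).

[Z] W. Zhou, *An exact strip observable and the half-plane one-arm probability for critical bond percolation on the square lattice*, arXiv:2609.18421.
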